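\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\one{\mathbf{1}}
\def\B{\mathbf{B}}
\def\eps{\varepsilon}
\newcommand{\res}{\operatorname{res}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Logarithmic Fluctuations for Multi-Type Internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the oil and water model, $n$ particles of each of two types start at the origin of $\Z^d$, and a site holding both types sends one particle of each to independent random neighbors. We show that for $d\ge2$ the resulting cluster is a Euclidean ball of radius $c\,n^{1/(d+2)}$ up to an $O(\log n)$ error, and that this order is optimal. We also prove, for every $d\ge1$, the scaling limit of the odometer conjectured by Candellero, Ganguly, Hoffman and Levine. The results hold for any number $k\ge2$ of types.
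\end{abstract}

Fix $d\ge1$ and $k\ge2$, and place $n$ particles of each of $k$ types at the origin of $\Z^d$. A site holding at least one particle of every type may {\bf fire}: it sends one particle of each type to a uniformly random neighbor, the $k$ choices being independent. Firing continues until no site can fire. The {\bf odometer} $u(x)$ is the number of times $x$ fires, and the {\bf cluster} is $A_n=\{x:u(x)>0\}$. Every particle ends in $A_n$ or adjacent to it. The case $k=2$ is the two-type version of internal diffusion limited aggregation (internal DLA) known as {\bf oil and water} \cite{BL,CGHL}.

Put $p=1/(2d)$, and let $\kappa$ be $\sqrt{1-p}$ times the expected maximum of $k$ independent standard Gaussians. In Lemma~\ref{profile} we construct a radial function $W$, positive inside the unit ball of $\R^d$ and zero outside it, with
\begin{equation}\label{pde}
p\,\nabla^2W=\kappa\sqrt W-m\,\delta_0,\qquad m=\kappa\int_{\R^d}\sqrt W<\infty .
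\end{equation}
Set
\[
R=(n/m)^{1/(d+2)},\qquad w_\rho(x)=\rho^4\,W(x/\rho),\qquad w=w_R ,
\]
and write $\B_r=\{x\in\Z^d:|x|<r\}$.

\begin{theorem}\label{main}
Let $d\ge2$. There is $c=c(d,k)>0$, and for each $\gamma$ there is $a=a(\gamma,d,k)$, such that for all large $n$ the following hold with probability at least $1-R^{-\gamma}$.
\begin{itemize}
\item[\em (a)] $\B_{R-a\log R}\subset A_n\subset\B_{R+a\log R}$.
\item[\em (b)] There is no $r$ with $\B_r\subset A_n\subset\B_{r+c\log R}$.
\item[\em (c)] If $d\ge3$, then $\B_{R-a(\log R)^{1/3}}\subset A_n$.
\end{itemize}
\end{theorem}

Part (a) comes from an estimate on the odometer that is valid up to the edge of the cluster and in every dimension. Let
\[
\ell=\log R\quad(d\ge2),\qquad\qquad \ell=\sqrt{R\log R}\quad(d=1).
\]

\begin{theorem}\label{odometer}
Let $d\ge1$. For all $\gamma,\eta>0$ there is $a$ such that for all large $n$, with probability at least $1-R^{-\gamma}$, we have $\B_{R-a\ell}\subset A_n\subset\B_{R+a\ell}$ and
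\[
|u(x)-w(x)|\le a\,\ell\,\bigl(\ell+(R-|x|)_+\bigr)^3\qquad\text{for all }|x|\ge\eta R .
\]
If $d=1$, the last bound holds for all $x$.
\end{theorem}

The Borel--Cantelli lemma gives the following, however the clusters for different $n$ are coupled.

\begin{corollary}\label{cor}
Almost surely, $n^{-4/(d+2)}u(\lfloor n^{1/(d+2)}x\rfloor)$ converges to $w_\rho(x)$, with $\rho=m^{-1/(d+2)}$, locally uniformly on $\R^d\setminus\{0\}$. For oil and water on $\Z$ the convergence is uniform on $\R$, the limit is
\[
\frac1{72\pi}\bigl((18\pi)^{1/3}-|x|\bigr)_+^4,
\]
and the endpoints of $A_n$ are $\pm(18\pi n)^{1/3}+O(n^{1/6}\sqrt{\log n})$.
\end{corollary}

For ordinary internal DLA, Jerison, Levine and Sheffield \cite{JLS1,JLS2} proved error bounds $O(\log r)$ in the plane and $O(\sqrt{\log r})$ for $d\ge3$, where $r$ is the radius. Theorem~\ref{main} shows that logarithmic roundness survives the passage to several types, but that the improvement in higher dimensions survives only on the inside. For $d\ge3$, parts (a)--(c) together show that the outer error has exact order $\log R$. We do not claim that the exponent $1/3$, or the error term for $d=1$, is optimal.

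The method of \cite{JLS1,JLS2} sums a harmonic function over the particles. That sum carries geometric information because each occupied site holds exactly one particle. Here the number of particles left at a site is unbounded, its fluctuations are as large as its mean, and a particle at rest can be set in motion again. A similar obstacle arises for activated random walk \cite{LS}.

We proceed differently. A discrete Tanaka formula shows that $u$ solves a semilinear equation with a random but \emph{increasing} nonlinearity, forced by a martingale. Monotonicity yields a maximum principle that compares $u$ with any deterministic approximate solution. One application proves the scaling limit. We then apply it in a shrinking sequence of cubes around a point of the sphere, converting the error at each scale into a small change of the radius $\rho$ in $w_\rho$. There are $O(\log R)$ scales, and on average each costs a bounded change of radius.

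Section~\ref{sec:main} deduces the theorems from three lemmas. Section~\ref{sec:est} collects the estimates needed for them, and Section~\ref{sec:lemmas} proves them.

\subsection*{A brief history of the problem}

The limit shape of internal DLA was found by Lawler, Bramson and Griffeath \cite{LBG}, and Lawler \cite{La} bounded the error by $r^{1/3}$ times a power of $\log r$. Logarithmic and sublogarithmic bounds are due to Jerison, Levine and Sheffield \cite{JLS1,JLS2} and to Asselah and Gaudilli\`ere \cite{AG1,AG2}, who also proved a lower bound of order $\sqrt{\log r}$ \cite{AG3}. See \cite{BSY} for recent work on cylinders.

Oil and water was proposed by Bond and Levine \cite{BL} as an abelian network with more than one kind of particle. Candellero, Ganguly, Hoffman and Levine \cite{CGHL} studied it on $\Z$. They showed that the odometer has order $n^{4/3}$ and that most particles stop within distance $n^{1/3+\eps}$. They also identified the limit in Corollary~\ref{cor} on the assumption that a scaling limit exists. Its existence, the distance reached by the farthest particle, and the spherical limit in dimensions $d\ge2$ were left open, and we know of no later progress on these questions. Candellero, Stauffer and Taggi \cite{CST} proved that the model started from a stationary configuration fixates at every density.

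Both \cite{CGHL} and \cite{CST} use the fact that oil--water pairs are lost on average only at sites where the two types are tied. Our identity \eqref{tanaka} is a site-by-site form of that observation. The stack construction goes back to Diaconis and Fulton \cite{DF}. Lemma~\ref{core} plays the role of the thin tentacle estimate \cite[Lemma~A]{JLS1}, and is a random counterpart of the nondegeneracy estimate for equations such as \eqref{pde} \cite{AP}. The iteration over scales is modeled on improvement of flatness for free boundaries, as in \cite{DS}.

\section{Proof of Theorems \ref{main} and \ref{odometer}}\label{sec:main}

The letters $c,C$ denote positive constants depending only on $d$ and $k$, while $C_\gamma$ may also depend on $\gamma$ and $\eta$. We write ``w.h.p.'' for ``with probability at least $1-R^{-\gamma}$ for all large $n$''. Since $\gamma$ is arbitrary, we may intersect finitely many such events. Let $Q(z,L)=\{x\in\Z^d:|x-z|_\infty<L\}$. For $\Omega\subset\Z^d$, let $\partial\Omega$ be the set of outside neighbors of $\Omega$, and $\overline\Omega=\Omega\cup\partial\Omega$.

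Give each site a stack of independent instructions, each a $k$-tuple of independent uniform neighbors. The $j$th firing of a site uses its $j$th instruction. Suppose each site $y$ has fired $u'(y)$ times, and let $I(x;u')$ be the minimum over the types of the number of particles that have been sent to $x$. It is {\bf legal} to fire $x$ exactly when
\begin{equation}\label{legal}
u'(x)<n\one_0(x)+I(x;u').
\end{equation}
Otherwise $x$ is {\bf stable}. A {\bf legal odometer} counts the firings in a finite legal sequence. Its support is connected and, if nonempty, contains the origin.

The process terminates almost surely. Indeed, during a run of firings that all send type 1 in direction $e_1$ and type 2 in direction $-e_1$, two given particles of these types can be fired together at most once, so such a run has length at most $n^2$. The right side of \eqref{legal} is nondecreasing in $u'$. Considering the first firing at which one legal sequence would exceed the odometer of another, completed one, we see that $u$ does not depend on the order of firing.

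\begin{lemma}\label{core}
{\em (A low odometer has an empty core)} There are $c_0,c,C>0$ such that for every cube $Q(z,D)$ not containing the origin,
\[
\PP\bigl(\text{some legal odometer $u'$ has $u'(z)>0$ and $u'\le c_0D^4$ on $Q(z,D)$}\bigr)\le Ce^{-cD}.
\]
\end{lemma}

By a union bound, w.h.p.\ the following holds for all $|z|\le10dR$ and all integers $D\ge C_\gamma\log R$ with $0\notin Q(z,D)$:
\begin{equation}\label{dead}
\text{every legal odometer that is at most $c_0D^4$ on $Q(z,D)$ vanishes at $z$.}
\end{equation}

\begin{lemma}\label{bulk}
{\em (Bulk estimate)} Let $\ell_0=\ell$ for $d\le2$ and $\ell_0=1$ for $d\ge3$. W.h.p., $\B_{R/2}\subset A_n$ and
\[
|u(x)-w(x)|\le C_\gamma\,\ell_0R^3
\]
for all $|x|\ge\eta R$, and for all $x$ if $d=1$.
\end{lemma}

\begin{lemma}\label{edge}
{\em (Edge estimate)} There is $\eta_0=\eta_0(d,k)>0$ such that w.h.p., for all $x$ with $t:=\bigl||x|-R\bigr|\le\eta_0R$,
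\begin{itemize}
\item[\em (a)] $|u(x)-w(x)|\le C_\gamma\,\ell\,(\ell+t)^3$;
\item[\em (b)] if $d\ge3$, then $w(x)-u(x)\le C_\gamma\,\ell_1(\ell_1+t)^3$, where $\ell_1=(\log R)^{1/3}$.
\end{itemize}
\end{lemma}

We first prove Theorem~\ref{odometer}. By Lemmas \ref{bulk} and \ref{edge}(a), w.h.p.
\begin{equation}\label{combined}
|u(x)-w(x)|\le C_\gamma\,\ell\,\bigl(\ell+\bigl||x|-R\bigr|\bigr)^3
\end{equation}
for $|x|\ge\min(\eta,\frac12)R$, and for all $x$ if $d=1$. Lemma~\ref{profile} gives $w(x)\ge c(R-|x|)_+^4$ for $|x|\ge R/2$. Hence $u>0$ on $\B_{R-a\ell}$ once $a$ is large.

For the outer bound let $b$ be a large constant, let $R+b\ell\le|z|<R+b\ell+1$, and put $D=\lfloor b\ell/(2\sqrt d)\rfloor$. On $Q(z,D)$ we have $w=0$, so \eqref{combined} gives $u\le C_\gamma b^3\ell^4\le c_0D^4$. By \eqref{dead}, $u(z)=0$. The cluster is connected and cannot cross this shell, so $A_n\subset\B_{R+b\ell}$. Outside that ball $u=w=0$, and Theorem~\ref{odometer} follows.

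This proves Theorem~\ref{main}(a). Part (c) follows from the same lower bound on $w$ and Lemma~\ref{edge}(b).

For part (b), let $h=\lfloor\log R/(4k\log2d)\rfloor$. Call a site $y$ \emph{straight} if the first instruction at each of $y,y+e_1,\dots,y+(h-1)e_1$ sends all $k$ particles in direction $e_1$. This has probability $p^{kh}\ge R^{-1/4}$. If a straight site $y$ fires, then each of $y+e_1,\dots,y+he_1$ in turn receives all types and fires.

For an integer $r\in[R/2,2R]$, the sites $(r-2)e_1+ie_2$ with $1\le i\le\sqrt R$ lie in $\B_r$ and are straight independently of one another. So outside an event of probability at most $2R\exp(-R^{1/4}/2)$, each such $r$ has a straight site among them. Then $\B_r\subset A_n$ forces $A_n$ to contain a point of norm at least $r+h-2$. By part (a) only these radii matter, and (b) follows.

\section{Profile, Green function and absorption estimates}\label{sec:est}

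Let $Pv(x)=p\sum_{y\sim x}v(y)$ and $\Delta v=Pv-v$. For finite $\Omega$, let $G_\Omega(x,y)$ be the expected number of visits to $y$ by a simple random walk from $x$ before it leaves $\Omega$. Thus $G_\Omega F=\sum_yG_\Omega(\cdot,y)F(y)$ vanishes off $\Omega$, and $-\Delta G_\Omega F=F$ on $\Omega$. We regard radial functions as functions of $r=|x|$.

\begin{lemma}\label{profile}
There is a radial solution $W$ of \eqref{pde} that vanishes for $r\ge1$, is smooth with $W'<0$ for $0<r<1$, and has the following properties.
\begin{itemize}
\item[\em (a)] $-r^{d-1}W'(r)$ increases to a finite positive limit as $r\downarrow0$.
\item[\em (b)] For $r<1$ near $1$, $W(r)=(1-r)^4\Phi(1-r)$, where $\Phi$ is analytic at $0$ and $\Phi(0)=(d\kappa/6)^2$.
\item[\em (c)] For $\rho\ge4$ and $|x|\ge\rho/2$,
\[
w_\rho(x)\asymp(\rho-|x|)_+^4,\qquad\partial_\rho w_\rho(x)\asymp(\rho-|x|)_+^3,\qquad\Delta w_\rho(x)=\kappa\sqrt{w_\rho(x)}+O(1).
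\]
\end{itemize}
\end{lemma}

\begin{proof}
Away from the origin the equation is $W''+(d-1)W'/r=2d\kappa\sqrt W$. Put $s=1-r$, $\theta=s\frac{d}{ds}$, $\alpha=(d\kappa/6)^2$ and $W=s^4(\alpha+\chi(s))$. The equation becomes
\[
(\theta+1)(\theta+6)\chi=\frac{(d-1)s}{1-s}\,(\theta+4)(\alpha+\chi)+q(\chi),
\]
where $q(\chi)=2d\kappa\sqrt{\alpha+\chi}-12\alpha-6\chi$ is analytic and $O(\chi^2)$. The operator on the left multiplies $s^j$ by $(j+1)(j+6)$. Inverting it gives a contraction on a small ball of power series $\sum_{j\ge1}\chi_js^j$ with norm $\sum|\chi_j|s_0^j$, provided $s_0$ is small. This proves (b).

Now continue the solution inward. The function
\[
F(r)=-r^{d-1}W'(r)=2d\kappa\int_r^1t^{d-1}\sqrt{W(t)}\,dt
\]
is positive and increases as $r$ decreases. So $W(t)\le F(r)\int_t^1s^{1-d}ds$ for $t\ge r$, which gives $F(r)\le C\sqrt{F(r)}$. Hence $F$ is bounded, the solution extends to $(0,1)$, and (a) holds. The divergence theorem gives \eqref{pde}.

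The first two claims in (c) follow from (b) and $\partial_\rho w_\rho=\rho^3(4W-rW')$, evaluated at $r=|x|/\rho$. The last follows from Taylor's theorem, since the third derivatives of $w_\rho$ are uniformly Lipschitz on $|x|\ge\rho/4$.
\end{proof}

For $d=1$ we have $W=\alpha(1-|x|)_+^4$ and $m=\kappa^2/9$. If also $k=2$, then $\kappa^2=1/(2\pi)$, which gives the constants in Corollary~\ref{cor}.

\begin{lemma}\label{green}
Let $Q=Q(z,L)$ with $L$ a positive integer, and let $y,y'$ be lattice points at sup-distance at most $L$ from $z$.
\begin{itemize}
\item[\em (a)] $\sum_xG_Q(y,x)\le CL^2$.
\item[\em (b)] $\|G_Q(y,\cdot)\|_2^2\le CL^3$ for all $d$, and $\|G_Q(y,\cdot)\|_2^2\le CL$ for $d\ge3$.
\item[\em (c)] For $d\ge2$, $\|G_Q(y,\cdot)-G_Q(y',\cdot)\|_2^2\le CL|y-y'|$.
\item[\em (d)] A walk started in $Q(z,L/2)$ leaves $Q$ at any given point with probability at most $CL^{1-d}$.
\end{itemize}
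\end{lemma}

\begin{proof}
We use the standard bounds \cite{LL} that $G_Q(y,x)$ is at most $CL$, $C\log(CL/(1+|x-y|))$ and $C(1+|x-y|)^{2-d}$ for $d=1$, $d=2$ and $d\ge3$ respectively. They give (a) and (b), and also (c) for $d\ge3$. For (c) with $d=2$, expand in the sine eigenfunctions of $Q$, indexed by $j\in\{1,\dots,2L-1\}^2$. Their eigenvalues are at least $c|j|^2/L^2$, so the squared norm is at most
\[
CL^2\sum_j|j|^{-4}\min\bigl(1,|j||y-y'|/L\bigr)^2\le CL|y-y'|\sum_j|j|^{-3}.
\]
For (d), compare with the exit distribution of the half-space bounded by the relevant face.
\end{proof}

We now derive the equation for the odometer. In the rest of this section, $u$ is the final odometer of any procedure that fires one site at a time, chooses the next site using only the past, and stops almost surely. Sites in a given set $\Omega$ must be fired legally. Sites outside $\Omega$ may be supplied with particles for free. The value $n=0$ is allowed.

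For a site $x$, record at each firing of a neighbor which types arrive at $x$. This gives a sequence of independent vectors in $\{0,1\}^k$ with independent Bernoulli$(p)$ coordinates. When the procedure stops, extend the sequence using fresh randomness. Let $S_x(j)$ be its partial sums, and let $\tau_x(j)$ be the number of coordinates at which $S_x(j)$ attains its minimum. At the next step this minimum rises by one with probability $p^{\tau_x(j)}$. Define the {\bf absorption} $g_x:\R\to[0,\infty)$ by
\[
g_x(pj)=\sum_{i<j}\bigl(p-p^{\tau_x(i)}\bigr)\qquad(j=0,1,2,\dots),
\]
with linear interpolation, and with $g_x=0$ on $(-\infty,0]$. Then $g_x$ is nondecreasing and $1$-Lipschitz. Since $\tau_x(0)=k\ge2$,
\begin{equation}\label{first}
g_x(t)\ge\tfrac12\min(t,p).
\end{equation}

The process $M_x(j)=\min S_x(j)-pj+g_x(pj)$ is a martingale with increments bounded by $1$. The neighbors of $x$ fire $Pu(x)/p$ times in all, and we put $M(x)=M_x(Pu(x)/p)$. The smallest number of particles of any type left at $x\in\Omega$ is $n\one_0(x)+\min S_x(Pu(x)/p)-u(x)$. Therefore
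\begin{equation}\label{tanaka}
\Delta u(x)+n\one_0(x)-g_x(Pu(x))+M(x)\ge0\qquad(x\in\Omega),
\end{equation}
with equality if $x$ is stable.

Let $f(t)=\EE g_x(t)$, so that $f(pj)=pj-\EE\min S_x(j)$. By the mean central limit theorem \cite{Es}, each coordinate of $S_x(j)$ can be coupled with a Gaussian of the same mean and variance so that their expected distance is at most $C$. Hence
\begin{equation}\label{mean}
f(t)=\kappa\sqrt{t_+}+O(1).
\end{equation}
For a deterministic function $v$ define its {\bf noise} and its {\bf residual} by
\[
\zeta_v(x)=M(x)-g_x(Pv(x))+f(Pv(x)),\qquad\res v=\Delta v+n\one_0-f(Pv).
\]
Lemma~\ref{profile}(c) gives $\sqrt{Pw_\rho}=\sqrt{w_\rho}+O(1)$ on $|x|\ge\rho/2$, and so
\begin{equation}\label{resedge}
|\res w_\rho(x)|\le C\qquad\text{for }|x|\ge\rho/2 .
\end{equation}

\begin{lemma}\label{conc}
{\em (Concentration)} Let $K_i$, $v_i$ and $U\ge1$ be finitely many deterministic functions, where $K_i$ has finite support and $Pv_i\le U$ on that support. Put
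\[
X=\sum_i\sum_xK_i(x)\zeta_{v_i}(x),\qquad\sigma^2=\sum_xU(x)\Bigl(\sum_i|K_i(x)|\Bigr)^2 .
\]
Then for all $\lambda>0$,
\[
\PP\bigl(|X|>\lambda\sigma,\ Pu\le U\text{ on the supports of all }K_i\bigr)\le Ce^{-c\lambda^2}.
\]
\end{lemma}

\begin{proof}
Let $K=\sum_iK_i$. As the procedure runs, $\sum_xK(x)M(x)$ is a martingale. When $y$ fires, it changes by at most $\sum_{x\sim y}|K(x)|$. The squares of these predictable bounds add up to at most $C\sum_xK(x)^2Pu(x)$, which is at most $C\sigma^2$ on the event considered. The exponential supermartingale in the proof of Azuma's inequality therefore bounds this part of $X$.

Next, $g_x(pj)=pj-\min S_x(j)+M_x(j)$ is the sum of a function of $j$ independent steps with bounded differences and a martingale with bounded increments. So $g_x(t)-f(t)$ is sub-Gaussian with variance proxy $CU(x)$ whenever $t\le U(x)$. By the triangle inequality for sub-Gaussian norms, the remaining contribution of $x$ to $X$ has variance proxy $CU(x)(\sum_i|K_i(x)|)^2$.

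Finally, let $x$ range over one residue class modulo $3\Z^d$. Each firing appends a fresh entry to at most one of the corresponding arrival sequences, and which one is determined by the past. Hence these sequences, and the functions $g_x$, are independent. Summing within each of the $3^d$ classes completes the proof.
\end{proof}

\begin{lemma}\label{comp}
{\em (Comparison)} Let $\Omega$ be finite, $v:\overline\Omega\to\R$, and $\psi=G_\Omega(\zeta_v+e)$ for some $e:\Omega\to\R$. Suppose that $b\ge|\psi|$ on $\overline\Omega$ and $\Delta b\le0$ on $\Omega$.
\begin{itemize}
\item[\em (a)] If $e\ge\res v$, and $u-v\le b$ on $\partial\Omega$, then $u-v\le b+\psi$ on $\Omega$.
\item[\em (b)] Suppose that $e=\res v$, and that each $x\in\Omega$ is stable or has $u(x)\ge v(x)$. If $v-u\le b$ on $\partial\Omega$, then $v-u\le b-\psi$ on $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) put $\chi=u-v-\psi-b$. By \eqref{tanaka}, $\Delta\chi(x)\ge g_x(Pu(x))-g_x(Pv(x))$ on $\Omega$. Since $b\ge|\psi|$, we have $Pu-Pv\ge P\chi$. As $g_x$ is nondecreasing and $1$-Lipschitz, it follows that $\Delta\chi\ge\min(P\chi,0)$. In other words $\chi\le(P\chi)_+\le P(\chi_+)$. Thus $\chi_+$ is subharmonic on $\Omega$. It vanishes on $\partial\Omega$, so it is zero.

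For (b) put $\chi=v-u+\psi-b$. At stable sites \eqref{tanaka} is an equality, and the same computation gives $\chi\le P(\chi_+)$. At the other sites $\chi\le0$. Again $\chi_+$ is subharmonic, and hence zero.
\end{proof}

\section{Proofs of main lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{core}]
We first introduce a local process. Fix a cube $Q=Q(y,\rho)$ and an integer $H\ge1$. Start with $Q$ empty and fire each site of $\partial Q$ exactly $H$ times. Then fire sites of $Q$ legally, at most $H$ times each, for as long as possible. The resulting odometer $\tilde u=\tilde u_{y,\rho,H}$ depends only on the stacks in $\overline Q$.

If $0\notin Q$ and a legal odometer $u'$ is at most $H$ on $\overline Q$, then $u'\le\tilde u$ on $Q$. To see this, consider the first firing in the sequence for $u'$ that takes a site $x\in Q$ above $\tilde u(x)$. Then $\tilde u(x)<H$, so $x$ is stable at the end of the local process. By \eqref{legal} and the monotonicity of $I$, that firing could not have been legal.

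We need two bounds on $\tilde u$. By \eqref{first}, $g_x(t)\ge pt/(2H)$ for $0\le t\le H$. Taking expectations in \eqref{tanaka} gives $\EE\tilde u\le(1-p/(2H))\,P\,\EE\tilde u$ on $Q$. Iterating $\rho$ times,
\begin{equation}\label{low}
\PP\bigl(\tilde u_{y,\rho,H}(y)\ge1\bigr)\le H\,e^{-p\rho/(2H)}.
\end{equation}

Next let $\rho_H=\lceil2\kappa^{-1/2}H^{1/4}\rceil$. We claim that for large $H$,
\begin{equation}\label{high}
\PP\bigl(\tilde u_{y,\rho_H,2H}(y)\ge H\bigr)\le e^{-c\rho_H}.
\end{equation}
Take $Q=Q(y,\rho_H)$ and $v(x)=H/2+2H|x-y|^2/\rho_H^2$. Then $v\ge2H$ on $\partial Q$. Also $\Delta v\le\kappa\sqrt H/2\le f(Pv)$ by \eqref{mean}, so $\res v\le0$. Lemma~\ref{comp}(a), with $e=0$ and constant $b$, gives
\[
\tilde u(y)\le H/2+2\max|G_Q\zeta_v| .
\]
Apply Lemma~\ref{conc} at each point of $Q$ with $U=CH$. By Lemma~\ref{green}(b), $\sigma^2\le CH\rho_H^3$. So the maximum is at least $H/4$ with probability at most $C\rho_H^d\exp(-cH/\rho_H^3)$. This proves \eqref{high}.

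Now fix a large power of two $H_*$. Call $y$ \emph{bad of type $0$} if the event in \eqref{low} occurs with $H=H_*$ and $\rho=H_*^2$. For a power of two $H\ge H_*$, call $y$ \emph{bad of type $H$} if the event in \eqref{high} occurs. Assign to the types the probability bounds and radii
\[
q_0=H_*e^{-pH_*/2},\quad r_0=H_*^2+1,\qquad q_H=e^{-c\rho_H},\quad r_H=H_*^2+C\rho_H .
\]
If $y$ is bad of type $i$, call $Q(y,r_i)$ a \emph{bad cube}. Badness depends only on the stacks in that cube.

Suppose that the event of the lemma occurs. We may assume that $D$ is large. Since the support of $u'$ is connected and contains $0$, it contains a path from $z$ to sup-distance $\lfloor D/2\rfloor$. We show that every site $x$ of this path lies in a bad cube.

If $u'\le H_*$ on the closure of $Q(x,H_*^2)$, then $x$ is bad of type $0$. Otherwise move to a site $y$ of that closure with $u'(y)>H_*$, and let $H$ be the power of two with $H\le u'(y)<2H$. If $u'<2H$ on the closure of $Q(y,\rho_H)$, then $y$ is bad of type $H$. If not, move to a site of this closure where $u'\ge2H$, and repeat. The radii $\rho_H$ grow geometrically, so on reaching level $H$ we are at sup-distance less than $r_H$ from $x$. As $u'\le c_0D^4$ on $Q(z,D)$, for small $c_0$ all the cubes examined stay in $Q(z,D)$ and the search ends. So $x$ lies in a bad cube.

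Selecting greedily in order of decreasing size, we get disjoint bad cubes whose threefold dilations cover the path. Among them is a chain of distinct cubes, of types $i_1,\dots,i_j$, such that the first dilation contains $z$, consecutive dilations meet or are adjacent, and $\sum_hr_{i_h}\ge cD$. For given types there are at most $\prod_hCr_{i_h}^{2d}$ such chains. By independence, each is bad with probability at most $\prod_hq_{i_h}$.

Choose $H_*$ so large that $C\sum_ir_i^{2d}\sqrt{q_i}\le1/2$. Then choose $\theta>0$ with $e^{\theta r_i}\le q_i^{-1/2}$ for every type $i$. The probability that a bad chain exists is at most
\[
e^{-c\theta D}\sum_{j\ge1}\Bigl(C\sum_ir_i^{2d}q_ie^{\theta r_i}\Bigr)^j\le e^{-c\theta D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{bulk}]
Let $\Omega=Q(0,\lceil3R\rceil)$, and let $u_\Omega$ be the final odometer when only sites of $\Omega$ are fired. Put
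\[
U=R^4+nG_\Omega(\cdot,0).
\]
This function is superharmonic on $\Omega$. On $\overline\Omega$ it is comparable to $R^4$, to $R^4\log(CR/(1+|x|))$, and to $n(1+|x|)^{2-d}$, for $d=1$, $d=2$ and $d\ge3$ respectively. By Lemma~\ref{profile}(a), $w\le CU$ on $\overline\Omega\setminus\{0\}$ and $w\ge cU$ on $\B_{R/2}\setminus\{0\}$.

\medskip\noindent\emph{An a priori bound.}
Each firing moves a particle of type 1. Extending the paths of these particles until they leave $\Omega$, we see that $u_\Omega(x)$ is at most the number of visits to $x$ by $n$ independent walks. For one walk this number $Y$ has mean $G_\Omega(0,x)$, and given $Y>0$ it is geometric with mean at most $CR$. Thus $\EE e^{\theta Y}\le\exp(2\theta G_\Omega(0,x))$ for $\theta=c/R$. By Markov's inequality, w.h.p.\ $u_\Omega\le2U$ everywhere, and then $Pu_\Omega\le2U$ on $\Omega$.

\medskip\noindent\emph{An approximate solution.}
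Let $\mathcal G$ be the Green function of $\Z^d$ for $d\ge3$, and minus the potential kernel for $d\le2$, so that $\Delta\mathcal G=-\one_0$. There is a radial function $\Gamma$ with $p\nabla^2\Gamma=-\delta_0$ and $|\mathcal G(x)-\Gamma(x)|\le C|x|^{-d}$ for $x\ne0$ \cite[Theorems 4.3.1 and 4.4.4]{LL}. For $d=1$ both equal $-|x|$. Define
\[
w^\sharp=w-n\Gamma,\qquad v=n\mathcal G+w^\sharp,
\]
with the convention $w^\sharp(0)=w^\sharp(e_1)$. Then $|v-w|\le Cn|x|^{-d}$ off the origin and $v(0)=v(e_1)+n$. In particular $|v|\le CU$.

We also have $v\ge cU$ on $\B_{R/2}$. This follows from the bound on $v-w$, except when $d\ge3$ and $|x|$ is bounded. In that case $W\sim m\Gamma$ at the origin gives $w^\sharp(x)=o(n)$, so $v(x)\ge cn$.

For $0<r\le4dR$ write $T(r)=(R/r)^{(d+1)/2}$. Lemma~\ref{profile} gives $\sqrt w\le CRrT$ and $|(\sqrt w)'|\le CRT$. Since
\[
(w^\sharp)'(r)=2d\kappa\,r^{1-d}\int_0^rt^{d-1}\sqrt{w(t)}\,dt,
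\]
the derivatives of $w^\sharp$ of order $j=1,2,3$ are at most $CRr^{3-j}T$.

For $r=|x|\ge2$, Taylor's theorem now gives $\Delta v=\kappa\sqrt w+O(RT)$. Moreover $|Pv-w|\le|v-w|+|\Delta v|\le C(RT)^2$, so $f(Pv)=\kappa\sqrt w+O(RT)$ by \eqref{mean}. For $|x|<2$, both $\Delta v+n\one_0=\Delta w^\sharp$ and $f(Pv)$ are $O(RT(1))$. Hence
\[
|\res v(x)|\le CR\,\bigl(R/(1+|x|)\bigr)^{(d+1)/2}\qquad(x\in\Omega).
\]

\medskip\noindent\emph{Comparison.}
Let $\sigma(y)^2=\sum_xG_\Omega(y,x)^2U(x)$. The Green function bounds quoted in Lemma~\ref{green} give
\[
\begin{array}{lll}
d=1:\quad&G_\Omega|\res v|\le CR^3\log R,\quad&\sigma^2\le CR^7,\\[2pt]
d=2:&G_\Omega|\res v|\le CR^3,&\sigma^2\le CR^6,\\[2pt]
d\ge3:&G_\Omega|\res v|\le CU/R,&\sigma^2\le CRU\le CU^2/R^3 .
\end{array}
\]
For the last line use $(d+1)/2\le d-1$ and $4-2d\le1-d$, together with
\[
\sum_{|x|\le CR}(1+|x-y|)^{2-d}(1+|x|)^{1-d}\le CR\,(1+|y|)^{2-d}\qquad(|y|\le CR).
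\]
This inequality follows by splitting the sum according to whether $|x-y|\ge|y|/2$.

Apply Lemma~\ref{conc} with $\lambda=C_\gamma\sqrt{\log R}$ at each $y\in\Omega$. We find that w.h.p.\ $\psi=G_\Omega(\zeta_v+\res v)$ satisfies $|\psi|\le b$, where $b=C_\gamma\ell_0U/R$. On $\partial\Omega$ we have $u_\Omega=0$ and $|v|\le CR^2\le b$. Both parts of Lemma~\ref{comp} apply, and
\[
|u_\Omega-v|\le C_\gamma\,\ell_0\,U/R\qquad\text{on }\Omega .
\]

In particular $u_\Omega>0$ on $\B_{R/2}$, and $|u_\Omega-w|\le C_\gamma\ell_0R^3$ for $|x|\ge\eta R$. For $d=1$ the latter holds for all $x$, because $v=w$ off the origin and $|v(0)-w(0)|\le CR^2$.

Finally, \eqref{dead} with $D=\lfloor R/2\rfloor$ shows that $u_\Omega(z)=0$ whenever $|z|_\infty=\lceil2R\rceil$. By connectedness no particle reaches $\partial\Omega$. So all sites are stable and $u=u_\Omega$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edge}{\rm(a)}]
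Let $\eps=\eps(d,k)$ be small, let $K\ge\gamma+d$ be large, and put $S=\lceil K\ell\rceil$. Let $L_0$ be the largest power of $4$ not exceeding $\eps R$. Set $L_j=4^{-j}L_0$, and let $J$ be the last index with $\eps^5L_J\ge S$. For $z\in\Z^d$ with $\bigl||z|-R\bigr|\le\sqrt d$, write
\[
Q_j=Q(z,L_j),\qquad D_j=Q(z,L_j/2).
\]
We will find integers $0=s_0\le s_1\le\dots\le s_J\le S$ and numbers $a_j\in[0,S]$, random and depending on $z$, such that
\begin{equation}\label{inv}
w_{R-s_j}-a_jL_j^3\le u\le w_{R+s_j}+a_jL_j^3\qquad\text{on }Q_j .
\end{equation}
By Lemma~\ref{bulk}, this holds w.h.p.\ for $j=0$ with $a_0=C_\gamma\ell_0$. Fix $C_3=C_3(d,k)$ so that $w_{R+S}+SL_j^3\le C_3L_j^4$ on $Q_j$ for all $j\le J$. For $|s|\le S$ define
\[
N_j(s)=L_j^{-3}\max\bigl|G_{D_j}(\zeta_{w_{R+s}}+\res w_{R+s})\bigr| .
\]

\medskip\noindent\emph{Step 1: passing to the next scale.}
Assume \eqref{inv} for some $j<J$, and write $L=L_j$. Put
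\[
s_{j+1}=s_j+\lceil C_2\eps^{-3}a_j\rceil,
\]
where $C_2=C_2(d,k)$ is large, and suppose that $s_{j+1}\le S$. We bound the two excesses $u-w_{R+s_{j+1}}$ and $w_{R-s_{j+1}}-u$ at points $x\in\partial D_j$.

If $|x|\le R-\eps L$, then by Lemma~\ref{profile}(c) the change of radius moves each profile by at least $c(s_{j+1}-s_j)(\eps L)^3\ge a_jL^3$. So neither excess is positive.

If $|x|\ge R+\eps L$, let $D=\lfloor\eps L/(2\sqrt d)\rfloor\ge S$. The cube $Q(x,D)$ lies in $Q_j$ and outside $\B_{R+S}$. On it, $u\le a_jL^3\le\eps^5L^4\le c_0D^4$. By \eqref{dead}, $u(x)=0$, and both excesses vanish.

On the remaining strip $\Sigma=\{x\in\partial D_j:\bigl||x|-R\bigr|<\eps L\}$, both excesses are at most $a_jL^3$. We claim that $\#\Sigma\le C\eps L^{d-1}$. Put $\nu=z/|z|$. Since $L\le\eps R$ and $\eps L\ge1$, points of $\Sigma$ satisfy $|\nu\cdot(x-z)|\le C\eps L$. Consider a face of $D_j$ normal to $e_i$. If $|\nu_h|\ge1/(4d)$ for some $h\ne i$, at most $C\eps L^{d-1}$ points of the face qualify. Otherwise $|\nu\cdot(x-z)|\ge L/4$ on the face, and none do. This proves the claim.

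By Lemma~\ref{green}(d), the harmonic measure of $\Sigma$ in $D_j$, seen from $Q_{j+1}$, is at most $C_1\eps$ with $C_1=C_1(d)$. Apply Lemma~\ref{comp} in $D_j$ to $v=w_{R\pm s_{j+1}}$ with $e=\res v$. For $b$ take $\max|\psi|$ plus $a_jL^3$ times the harmonic measure of $\Sigma$. On $Q_{j+1}$ both excesses are then at most
\[
\bigl(C_1\eps a_j+2\max_\pm N_j(\pm s_{j+1})\bigr)L^3 .
\]
Choose $\eps$ with $64C_1\eps\le1/2$. Since $L^3=64L_{j+1}^3$, we obtain \eqref{inv} at level $j+1$ with
\begin{equation}\label{rec}
a_{j+1}=\tfrac12a_j+128\max_\pm N_j(\pm s_{j+1}).
\end{equation}

\medskip\noindent\emph{Step 2: the total noise.}
We claim that w.h.p.\ the following holds for all $z$, all $j<J$, both signs, and all integer sequences $0\le s_1\le\dots\le s_{j+1}\le S$:
\begin{equation}\label{total}
\text{if $u\le C_3L_i^4$ on $Q_i$ for all $i\le j$, then}\quad\sum_{i\le j}N_i(\pm s_{i+1})\le C\sqrt K\,\ell .
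\end{equation}
By \eqref{resedge} and Lemma~\ref{green}(a), the residuals contribute at most $\sum_iC/L_i\le C$. It remains to bound $\sum_{i\le j}\max|X_i|$, where
\[
X_i=L_i^{-3}G_{D_i}\zeta_{v_i},\qquad v_i=w_{R\pm s_{i+1}} .
\]

For $x\in D_0$, let $h(x)$ be the largest $i\le j$ with $x\in D_i$, and set $U(x)=C_3L_{h(x)}^4$. Then $Pv_i\le U$ on $D_0$, and under the hypothesis of \eqref{total} also $Pu\le U$. If $K_i$ is supported in $D_i$, the Cauchy--Schwarz inequality with weights $4^{h(x)-i}$ gives
\begin{equation}\label{variance}
\sum_xU(x)\Bigl(\sum_{i\le h(x)}|K_i(x)|\Bigr)^2\le C\sum_xL_{h(x)}^4\sum_{i\le h(x)}4^{h(x)-i}K_i(x)^2\le C\sum_iL_i^4\|K_i\|_2^2 .
\end{equation}

If $d=1$, then Lemma~\ref{green}(b) and \eqref{variance} give $\sigma^2\le CL_i$ for each value $X_i(y)$. By Lemma~\ref{conc} and a union bound over $z,i,y$ and $\pm s_{i+1}$, w.h.p.\ $\max|X_i|\le C\sqrt{KL_i\log R}$. Summing over $i$ proves \eqref{total}.

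If $d\ge2$, we use chaining at all scales simultaneously. For $y\in D_i$ and $1\le q\le\log_2L_i$, let $\pi_q(y)$ be a point of $z+2^{-q}L_i\Z^d$ nearest to $y$. Let $\pi_q(y)=y$ for larger $q$, and let $\pi_0(y)$ be a fixed point of $\partial D_i$, where $X_i=0$. The pair $(\pi_q(y),\pi_{q-1}(y))$ takes at most $2^{Cq}$ values, and its two points are within distance $C2^{-q}L_i$. We have
\[
\sum_{i\le j}\max|X_i|\le\sum_{q\ge1}Y_q,\qquad Y_q=\sum_{i\le j}\max_{y\in D_i}\bigl|X_i(\pi_qy)-X_i(\pi_{q-1}y)\bigr| .
\]
Choosing a pair and a sign for each $i$ expresses $Y_q$ as the maximum of at most $2^{CqJ}$ sums of the form in Lemma~\ref{conc}, with
\[
K_i=\pm L_i^{-3}\bigl(G_{D_i}(\pi_qy_i,\cdot)-G_{D_i}(\pi_{q-1}y_i,\cdot)\bigr).
\]
By \eqref{variance} and Lemma~\ref{green}(c), each of these sums has $\sigma^2\le C2^{-q}J$.

There are at most $2^{S+J+1}$ sequences $(s_i)$ and $CR^d$ points $z$, and $J\le\log R$. Take $\lambda^2=C'(q+K)\log R$ in Lemma~\ref{conc}, with $C'=C'(d,k)$ large. A union bound over all these choices, including $j$ and $q$, shows that w.h.p.
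\[
Y_q\le C\,2^{-q/2}\sqrt{q+K}\,\log R
\]
in every case where the hypothesis of \eqref{total} holds. Summing over $q$ proves \eqref{total}.

\medskip\noindent\emph{Step 3: the induction.}
Suppose that \eqref{inv} holds through level $j<J$, with $s_i,a_i\le S$. Then the hypothesis of \eqref{total} holds through level $j$. Using \eqref{rec}, and \eqref{total} for the steps already taken, we get $\sum_{i\le j}a_i\le2a_0+C\sqrt K\ell$. Therefore
\[
s_{j+1}\le J+C_2\eps^{-3}\sum_{i\le j}a_i\le C_\gamma\sqrt K\,\ell\le S,
\]
provided $K$ is large in terms of $\gamma,d,k$. So Step 1 applies. One more use of \eqref{total} gives $a_{j+1}\le S$, and the induction continues to $j=J$.

Let $\eta_0=\eps/8$, and suppose that $t=\bigl||x|-R\bigr|\le\eta_0R$. Choose $z$ nearest to $Rx/|x|$, so that $x\in Q_0$. Take the largest $j\le J$ with $x\in Q_j$. Then $L_j\le C(t+S)$. By \eqref{inv} and Lemma~\ref{profile}(c), $|u(x)-w(x)|\le CS(S+t)^3$.
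\end{proof}

\begin{proof}[Proof of Lemma \ref{edge}{\rm(b)}]
We repeat the lower half of the iteration and continue it below the scale $\log R$. At those scales we have no suitable upper bound on $u$, so we replace $u$ by a capped local process.

Keep $\eps$, $L_j$, $Q_j$ and $D_j$ as above, but let $J$ be the last index with $L_J\ge K\ell_1$. Define deterministic sequences by $s_0=0$, $a_0=C_\gamma$ and
\[
s_{j+1}=s_j+C_2\eps^{-3}a_j,\qquad a_{j+1}=\tfrac12a_j+C_\gamma\sqrt{(\log R)/L_j}\,.
\]
Then $\sum_{j\le J}a_j\le C_\gamma(1+K^{-1/2}\ell_1)$. For large $K$, all the $s_j$ and $a_j$ with $j\le J$ are therefore at most $\eps^5L_J$. We show that w.h.p., for all $z$ and all $j\le J$,
\begin{equation}\label{invlow}
u\ge w_{R-s_j}-a_jL_j^3\qquad\text{on }Q_j .
\end{equation}
The case $j=0$ is Lemma~\ref{bulk}, since $\ell_0=1$.

For $j<J$ put $L=L_j$, and consider the following process. Fire each $x\in\partial D_j$ exactly $\lceil(w_{R-s_j}(x)-a_jL^3)_+\rceil$ times. Then fire sites of $D_j$ legally, at most $\lceil C_3L^4\rceil$ times each, for as long as possible. Let $\tilde u$ be the odometer. If \eqref{invlow} holds at level $j$, then $\tilde u\le u$ on $\partial D_j$. Since every site is stable for $u$, the monotonicity in \eqref{legal} gives $\tilde u\le u$ on $D_j$ as well.

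Let $v=w_{R-s_{j+1}}$. Every site of $D_j$ is stable for $\tilde u$ or has $\tilde u\ge C_3L^4\ge v$, so Lemma~\ref{comp}(b) applies to $\tilde u$. As in Step 1, $v-\tilde u\le0$ on $\partial D_j\setminus\Sigma$ and $v-\tilde u\le a_jL^3$ on $\Sigma$. The cap lets us take $U=CL^4$ in Lemma~\ref{conc}, and Lemma~\ref{green}(b) then gives $\sigma^2\le CL^5$. Together with \eqref{resedge}, this shows that w.h.p., simultaneously for all $z$ and $j$, the function $\psi$ for this process satisfies $\max|\psi|\le C_\gamma L^{5/2}\sqrt{\log R}$.

Hence on $Q_{j+1}$,
\[
v-u\le v-\tilde u\le C_1\eps a_jL^3+2\max|\psi|\le a_{j+1}L_{j+1}^3,
\]
provided the constant in the definition of $a_{j+1}$ is large enough. This proves \eqref{invlow}. Choosing $z$ and $j$ as at the end of part (a) gives $w(x)-u(x)\le C_\gamma\ell_1(\ell_1+t)^3$.
\end{proof}

\begin{thebibliography}{CGHL}

\bibitem[AP]{AP} H.~W. Alt and D. Phillips, A free boundary problem for semilinear elliptic equations, \emph{J. Reine Angew. Math.} 368 (1986), 63--107.

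\bibitem[AG1]{AG1} A. Asselah and A. Gaudilli\`ere, From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models, \emph{Ann. Probab.} 41 (2013), 1115--1159.

\bibitem[AG2]{AG2} A. Asselah and A. Gaudilli\`ere, Sublogarithmic fluctuations for internal DLA, \emph{Ann. Probab.} 41 (2013), 1160--1179.

\bibitem[AG3]{AG3} A. Asselah and A. Gaudilli\`ere, Lower bounds on fluctuations for internal DLA, \emph{Probab. Theory Related Fields} 158 (2014), 39--53.

\bibitem[BL]{BL} B. Bond and L. Levine, Abelian networks I. Foundations and examples, \emph{SIAM J. Discrete Math.} 30 (2016), 856--874.

\bibitem[BSY]{BSY} A. Bou-Rabee, V. Silvestri and A. Yadin, Gaussian fluctuations for internal DLA on cylinders, arXiv:2604.21142.

\bibitem[CGHL]{CGHL} E. Candellero, S. Ganguly, C. Hoffman and L. Levine, Oil and water: a two-type internal aggregation model, \emph{Ann. Probab.} 45 (2017), 4019--4070.

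\bibitem[CST]{CST} E. Candellero, A. Stauffer and L. Taggi, Abelian oil and water dynamics does not have an absorbing-state phase transition, \emph{Trans. Amer. Math. Soc.} 374 (2021), 2733--2752.

\bibitem[DS]{DS} D. De Silva, Free boundary regularity for a problem with right hand side, \emph{Interfaces Free Bound.} 13 (2011), 223--238.

\bibitem[DF]{DF} P. Diaconis and W. Fulton, A growth model, a game, an algebra, Lagrange inversion, and characteristic classes, \emph{Rend. Sem. Mat. Univ. Politec. Torino} 49 (1991), 95--119.

\bibitem[Es]{Es} C.-G. Esseen, On mean central limit theorems, \emph{Kungl. Tekn. H\"ogsk. Handl. Stockholm} 121 (1958).

\bibitem[JLS1]{JLS1} D. Jerison, L. Levine and S. Sheffield, Logarithmic fluctuations for internal DLA, \emph{J. Amer. Math. Soc.} 25 (2012), 271--301.

\bibitem[JLS2]{JLS2} D. Jerison, L. Levine and S. Sheffield, Internal DLA in higher dimensions, \emph{Electron. J. Probab.} 18 (2013), no.~98; arXiv:1012.3453.

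\bibitem[La]{La} G.~F. Lawler, Subdiffusive fluctuations for internal diffusion limited aggregation, \emph{Ann. Probab.} 23 (1995), 71--86.

\bibitem[LBG]{LBG} G.~F. Lawler, M. Bramson and D. Griffeath, Internal diffusion limited aggregation, \emph{Ann. Probab.} 20 (1992), 2117--2140.

\bibitem[LL]{LL} G.~F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem[LS]{LS} L. Levine and V. Silvestri, Universality conjectures for activated random walk, \emph{Probab. Surv.} 21 (2024), 1--27.

\end{thebibliography}

\end{document}
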